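\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[a4paper,margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Cone}{\mathfrak C}
\newcommand{\BB}{\mathbb B}
\newcommand{\calA}{\mathcal A}
\newcommand{\calK}{\mathcal K}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\bary}{bar}

\title{Convexity on cones and min--max harmonic spheres\\ in $\CAT(1)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
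\maketitle

\begin{abstract}
Sacks and Uhlenbeck (Ann.\ of Math.\ 113 (1981)) proved that a closed
Riemannian manifold with $\pi_k\ne0$ for some $k\ge2$ contains a minimal
$2$-sphere. For compact metric spaces of curvature bounded above, this was
known when $\pi_2\ne0$, where the sphere comes from minimisation. When
$\pi_2=0$ one has to find a saddle point, in a space of maps that has no
differentiable structure.

We prove the theorem for all compact locally $\CAT(1)$ spaces $X$. More
generally, for every $n\ge2$ and every homotopy class of compact families of
maps from a closed $n$-manifold to $X$, the min--max value of the $n$-energy
equals the energy of an $n$-harmonic map plus the energies of finitely many
$n$-harmonic spheres. In particular $X$ contains a nonconstant $n$-harmonic
$n$-sphere if $\pi_k(X)\ne0$ for some $k\ge n$.

The proof adapts Laschos's transfer of convexity from a metric cone to its
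unit sphere. Power energies are convex for maps into the cone over $X$, and
therefore semiconvex on their sublevels for maps into $X$. This property
replaces both the gradient flow and the Euler--Lagrange equation.
\end{abstract}

\section*{How this paper was prepared}

The text and the proofs were produced by an AI assistant. They have not been
checked in a proof assistant. The results taken from the literature are
stated in Section~\ref{sec:prelim} and in the proof of
Corollary~\ref{cor:two}.

\tableofcontents

\section{Introduction}

\subsection{The classical theory}

Let $M$ be a closed Riemannian manifold of dimension $n\ge2$. The energy
\[
 E(u)=\frac1n\int_M|\nabla u|^n
\]
of a map $u:M\to X$ is conformally invariant, so sequences of almost critical
maps can concentrate at points. For $n=2$ and a closed Riemannian manifold
$X$, Sacks and Uhlenbeck \cite{SU} showed that concentration produces harmonic
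spheres. They deduced that $X$ contains a branched minimal $2$-sphere unless it
is aspherical, that is, unless $\pi_k(X)=0$ for all $k\ge2$.

There is also a quantitative form. A homotopy class $\calA$ of families
$(F_p)_{p\in P}$ of maps $M\to X$ has the \emph{width}
\[
 W=\inf_{F\in\calA}\ \sup_{p\in P}E(F_p).
\]
For $n=2$ the width is the total energy of a harmonic map and finitely many
harmonic spheres; see Jost \cite{Jost}, Colding and Minicozzi \cite{CM} and
Lamm \cite{Lamm}. For $n\ge3$ and smooth targets, nonconstant $n$-harmonic
spheres were recently obtained by min--max by Martino, Mazowiecka and
Schikorra \cite{MMS}.

\subsection{The gap}

The energy makes sense for metric targets \cite{KS}, and a map is then called
harmonic if it minimises the energy locally. A natural class of targets is
that of compact locally $\CAT(1)$ spaces. Up to scaling it contains all compact
Riemannian manifolds, with or without boundary \cite{ABB}. It also contains all
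finite connected flag complexes with the all-right spherical metric
\cite[Ch.~II.5]{BH}.

For these targets Breiner, Fraser, Huang, Mese, Sargent and Zhang \cite{B2}
proved a dichotomy: a map from a closed surface is homotopic to a harmonic map,
or $X$ contains a harmonic $2$-sphere. Breiner and Lakzian \cite{BL} described
the bubbling of sequences of harmonic maps. Meier, Vikman and Wenger \cite{MVW}
constructed energy minimising spheres in a much larger class of metric spaces.
The two existence theorems yield a sphere when $\pi_2(X)\ne0$. They give
nothing when $\pi_2(X)=0$, for example for a singular metric on $S^3$, because
minimisation then leads to a constant map. To our knowledge this half of the
Sacks--Uhlenbeck theorem has remained open.

The smooth proofs use tools that are missing here. The maps into $X$ do not
form a Banach manifold, so there is no pseudo-gradient field. There is also no
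equation from which estimates for approximate solutions could be derived.

\subsection{Min--max in singular spaces}

\emph{The results.} Let $X$ be compact and locally $\CAT(1)$, and let $n\ge2$.
We show that every width has the form
\[
 W=E(u)+E(\phi_1)+\dots+E(\phi_l),
\]
where $u:M\to X$ and $\phi_i:S^n\to X$ are H\"older continuous and locally
energy minimising (Theorem~\ref{thm:main}). If $\pi_k(X)\ne0$ for some
$k\ge n$, it follows that $X$ contains a nonconstant $n$-harmonic $n$-sphere
(Corollary~\ref{cor:spheres}). For $n=2$ this is the Sacks--Uhlenbeck theorem.
In that case the spheres are Lipschitz and conformal, and every nontrivial
width of $2$-spheres is at least $4\pi$ (Corollary~\ref{cor:two}). We do not
assume that $X$ is finite-dimensional or that its geodesics extend.

\emph{The mechanism.} The idea comes from the work of Laschos \cite{Las} on
Hellinger--Kantorovich geometry. A geodesic of the unit sphere of a metric cone
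spans a flat sector. A function that is convex along the chord of this sector
is semiconvex along the arc, with a loss given by its radial derivative
\cite[Thm.~3.2]{Las}. For sums of powers the radial derivative is bounded by
the function itself, which gives semiconvexity on sublevels
\cite[Thm.~3.8]{Las}.

We apply this argument at each point of $M$, in the cone over $X$, to
\[
 E_\sigma=E+\sigma G,\qquad G(u)=\frac1{2n}\int_M|\nabla u|^{2n}.
\]
The outcome is that $E_\sigma$ is semiconvex on sublevels with respect to the
\emph{uniform} distance (Proposition~\ref{prop:convex}). Sublevels are compact
for that distance. A whole family can therefore be pushed down by moving it
towards finitely many fixed maps, although $E_\sigma$ is only lower
semicontinuous. This produces critical maps at the min--max level.

\emph{Removing the perturbation.} Moving a critical map along chords gives a
variational inequality in which the radial term takes the place of the second
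fundamental form of the target (Lemma~\ref{lem:EL}). The exponent $2n$ makes
critical maps stationary under deformations of the domain as well
(Lemma~\ref{lem:stat}). These two facts suffice to let $\sigma\to0$ without
losing energy.

\subsection{Other ideas that we use}

Perturbing the energy by a higher power goes back to \cite{SU}. The choice of
good values of $\sigma$ is Struwe's monotonicity trick \cite{Str}, and its use
for the energy identity is due to Lamm \cite{Lamm}. Our deformation is in the
spirit of nonsmooth critical point theory \cite{DM}. Maps into $\CAT(1)$ spaces
were lifted to the cone in \cite{B1}, in order to study the regularity of
minimisers. Smoothing by averages in the critical dimension follows \cite{BN},
and the treatment of necks and bubbles follows \cite{SU,DT,Par}.
Lemma~\ref{lem:min} is a metric relative of the uniqueness theorems for maps
with small image in \cite{JK,FR}.

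\subsection{Contents of the sections}

\emph{Section~\ref{sec:prelim} (preliminaries)} recalls the cone and Sobolev
maps and establishes the basic properties of the width.
\emph{Section~\ref{sec:crit} (critical maps)} transfers convexity from the cone
and solves the perturbed min--max problem.
\emph{Section~\ref{sec:reg} (regularity)} proves estimates independent of
$\sigma$ and identifies the limits.
\emph{Section~\ref{sec:main} (bubbling)} proves the main theorem, and
\emph{Section~\ref{sec:open}} lists open problems.

Throughout, $M$ is a closed connected Riemannian manifold of dimension
$n\ge2$, and $X$ is a compact geodesic metric space that is locally $\CAT(1)$.
We fix $r_0\in(0,1)$ such that on balls of radius $4r_0$ the metric of $M$ is,
in normal coordinates, within a factor $2$ of the Euclidean one. Constants $C$
depend only on $M$ unless we say otherwise.

\section{The cone, Sobolev maps and the width}\label{sec:prelim}

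The first two subsections consist of known facts and one immediate
consequence. In the third we smooth families of maps by barycentres.

\subsection{The cone over $X$}

By compactness, all sufficiently small triangles in $X$ satisfy the $\CAT(1)$
comparison. Hence $X$ becomes $\CAT(1)$ when its metric is multiplied by a large
constant. This multiplies $E$ by a constant and preserves local minimisers. We
therefore assume that $X$ is $\CAT(1)$, except in Corollary~\ref{cor:two}.

Let $\Cone$ be the Euclidean cone over $X$. For $v=(r,x)$ and $w=(s,y)$ put
\[
 |v|=r,\qquad \langle v,w\rangle=rs\cos\min\{d(x,y),\pi\},\qquad
 |v-w|^2=|v|^2+|w|^2-2\langle v,w\rangle ,
\]
and $\Pi v=x$ if $r>0$. With the distance $|v-w|$ the cone is a complete
$\CAT(0)$ space \cite[Thm.~II.3.14]{BH}. Its unit ball $\BB=\{|v|\le1\}$ is
compact and convex. We identify $X$ with $\{|v|=1\}$ and measure distances in
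$X$ by $|x-y|$. This distance is bi-Lipschitz equivalent to $d$ and gives
curves the same speed.

We write $c=(1-t)v+tw$ for the point at time $t$ on the geodesic from $v$ to
$w$. That geodesic is a chord of a flat sector, or it passes through the
vertex. In both cases
\begin{equation}\label{eq:sector}
 |c|^2=(1-t)|v|^2+t|w|^2-t(1-t)|v-w|^2,\qquad
 \langle v,c\rangle=(1-t)|v|^2+t\langle v,w\rangle .
\end{equation}
For $v,w$ different from the vertex and $x\in X$, the definitions give
\begin{equation}\label{eq:proj}
 |v-w|^2=(|v|-|w|)^2+|v||w|\,|\Pi v-\Pi w|^2,\qquad |\Pi v-x|\le2|v-x| .
\end{equation}
If $c'=(1-t)v'+tw'$, then by \cite[Prop.~II.2.2]{BH} and
\cite[Cor.~2.1.3]{KS},
\begin{align}
 |c-c'|&\le(1-t)|v-v'|+t|w-w'|,\label{eq:cat1}\\
 |c-c'|^2&\le(1-t)|v-v'|^2+t|w-w'|^2-t(1-t)\big(|v-w|-|v'-w'|\big)^2 .
 \label{eq:cat2}
\end{align}
Finally, a measurable map $w$ from a probability space to $\BB$ has a
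barycentre $\bary(w)\in\BB$. It depends only on the law of $w$, equals the
value of $w$ if $w$ is constant, and satisfies \cite[Thm.~6.3]{Stu}
\begin{equation}\label{eq:bar}
 |\bary(w)-\bary(w')|\le\int|w-w'| .
\end{equation}

\subsection{Sobolev maps}

Let $q\ge2$ and let $U$ be a Riemannian manifold of finite volume. A measurable
map $u:U\to\BB$ belongs to $W^{1,q}$ if the functions $|u-y|$, $y\in\BB$, lie
in $W^{1,q}(U)$ and their gradients have a common majorant in $L^q$. We use the
following standard facts \cite{KS,HKST,LW}.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} In a chart, $u\in W^{1,q}$ if and only if $u$ has
 representatives that are absolutely continuous on almost all coordinate lines,
 with speeds in $L^q$. The speed along a smooth vector field $Z$ is
 $|Zu|=\sup_i|Z|u-y_i||$ a.e., where $\{y_i\}$ is dense in $\BB$. Since $\Cone$
 is $\CAT(0)$, we have $|Zu|^2=\pi_u(Z,Z)$ for a nonnegative symmetric tensor
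 $\pi_u$ \cite[Sec.~2.3]{KS}, and $\pi_{u\circ\Phi}=\Phi^*\pi_u$ for
 diffeomorphisms $\Phi$. We put $|\nabla u|^2=\operatorname{tr}\pi_u$.
\item\label{S2} If $A$ is a ball $B_r$, an annulus $B_r\setminus B_{r/2}$ or a
 sphere $\partial B_r$ in $M$, with $r\le2r_0$, then
 \[
  \fint_A\int_A|u(x)-u(z)|^q\dd x\dd z\le C_q\,r^q\int_A|\nabla u|^q .
 \]
\item\label{S3} Morrey's embedding theorem and his Dirichlet growth theorem
 hold for $u$, since they hold uniformly for the functions $|u-y|$.
\item\label{S4} If $u_j\to u$ uniformly and $|\nabla u_j|\rightharpoonup h$ in
 $L^q$, then $u\in W^{1,q}$ and $|\nabla u|\le h$.
\end{enumerate}
On $C(M,X)$ we use the distance $\|u-v\|=\max_M|u-v|$, and we set $E$ or $G$
equal to $+\infty$ outside the corresponding Sobolev class. By \ref{S3} and
\ref{S4}, both functionals are lower semicontinuous and the sublevels of $G$
are compact.

\begin{definition}[Harmonic maps]
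A continuous map $u\in W^{1,n}(M,X)$ is \emph{$n$-harmonic} if every point lies
in an open ball $B$ such that $E(u)\le E(v)$ for all $v\in W^{1,n}(M,X)$ with
$v=u$ outside $B$.
\end{definition}

For $n=2$ this is the notion of \cite{B2,BL}. For smooth targets it implies the
usual Euler--Lagrange equation.

\begin{lemma}[Chords and radial projection]\label{lem:chord}
Let $u,w\in W^{1,q}(U,\BB)$, let $\eta:U\to[0,1]$ be Lipschitz, and put
$c=(1-\eta)u+\eta w$. Then $c\in W^{1,q}$ and
\begin{equation}\label{eq:chord}
 |\nabla c|\le(1-\eta)|\nabla u|+\eta|\nabla w|+|u-w||\nabla\eta| .
\end{equation}
If $\eta\equiv\frac12$, then
\begin{equation}\label{eq:mid}
 |\nabla c|^2\le\tfrac12|\nabla u|^2+\tfrac12|\nabla w|^2
 -\tfrac14\big|\nabla|u-w|\big|^2 .
\end{equation}
For every $c\in W^{1,q}(U,\BB)$ with $|c|\ge\frac12$ we have
$\Pi c\in W^{1,q}$ and $|\nabla\Pi c|\le|\nabla c|/|c|$.
\end{lemma}

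\begin{proof}
Changing the time parameter on a chord by $\delta$ moves the point by
$\delta|u-w|$. Together with \eqref{eq:cat1}, \eqref{eq:cat2} and
\eqref{eq:proj}, this gives the three inequalities for the speeds along any
vector field. Sum over an orthonormal frame, using Minkowski's inequality for
\eqref{eq:chord}.
\end{proof}

\subsection{Smoothing and the width}

For measurable $w:M\to\BB$ and $0<r\le r_0$, let $S_rw(x)$ be the barycentre of
$y\mapsto w(\exp_xy)$ for the uniform probability measure on
$\{|y|\le r\}\subset T_xM$. Put $S_0w=w$.

\begin{lemma}[Smoothing]\label{lem:smooth}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item $S_rw$ is $C/r$-Lipschitz. As $r\to0$ it converges to $w$ a.e., and
 locally uniformly on open sets where $w$ is continuous. The map
 $(r,w)\mapsto S_rw$ is continuous from $[0,r_0]\times C(M,X)$ to $C(M,\BB)$.
\item If $w\in W^{1,n}$, then $|\nabla S_rw|\le h_r$ for functions $h_r$ with
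 \[
  h_r\le Cr^{-1}\|\nabla w\|_{L^n},\qquad
  \|h_r\|_{L^n}\le(1+Cr)\|\nabla w\|_{L^n},\qquad
  h_r\to|\nabla w|\ \text{in }L^n .
 \]
\item If $w\in W^{1,n}(M,X)$, then $|S_rw|\ge1-C\|\nabla w\|_{L^n}$.
\end{enumerate}
The convergence statements also hold locally on $\R^n$.
\end{lemma}

\begin{proof}
The averaging measures at $x$ and $x'$ differ by at most $Cd(x,x')/r$ in total
variation. Coupling them and using \eqref{eq:bar} gives the Lipschitz bound.
The rest of (a) follows from \eqref{eq:bar} and Lebesgue's differentiation
theorem.

For (b), take a local orthonormal frame $(e_i)$ and put
$T_y(x)=\exp_x(\sum y^ie_i(x))$. For $|y|\le r$ the differential of $T_y$ is
within $Cr$ of an isometry; we decrease $r_0$ so that $T_y$ is a local
diffeomorphism. By \eqref{eq:bar}, \ref{S1} and Fubini's theorem,
$|ZS_rw|\le\fint|Z(w\circ T_y)|\dd y$ a.e. Minkowski's inequality gives
\[
 |\nabla S_rw|(x)\le h_r(x):=(1+Cr)\fint_{|y|\le r}|\nabla w|(\exp_xy)\dd y ,
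\]
and these averages have the stated properties.

For (c), note that
$1-|S_rw(x)|\le|S_rw(x)-w(z)|\le\fint|w(\exp_xy)-w(z)|\dd y$ for a.e.\ $z$.
Average over $z\in B_r(x)$ and use \ref{S2} with $q=n$.
\end{proof}

Let $P$ be a nonempty compact metric space. A \emph{family} is a continuous map
$F:P\to C(M,X)$, and the maps $F_p$ are its \emph{slices}. For a homotopy class
$\calA$ of families and $\sigma>0$ put
\[
 W=\inf_{F\in\calA}\sup_{p}E(F_p),\qquad
 W_\sigma=\inf_{F\in\calA}\sup_{p}E_\sigma(F_p).
\]
We call $\calA$ \emph{trivial} if it contains a family of constant maps.

\begin{lemma}[The width]\label{lem:width}
The function $\sigma\mapsto W_\sigma$ is finite and nondecreasing, and
$W_\sigma\to W$ as $\sigma\downarrow0$. If $\calA$ is not trivial, then $W>0$.
\end{lemma}

\begin{proof}
Let $F\in\calA$. By Lemma~\ref{lem:smooth}(a), $|S_rF_p|\to1$ uniformly on
$P\times M$. So for small $r$ the family $F^r=\Pi S_rF$ belongs to $\calA$, and
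its slices are uniformly Lipschitz. Hence $W_\sigma<\infty$ and
$\lim_{\sigma\downarrow0}W_\sigma\le\sup_pE(F^r_p)$. By Lemmas~\ref{lem:chord}
and~\ref{lem:smooth}(b), the right-hand side is at most
$(1+o(1))\sup_pE(F_p)$ as $r\to0$. Since $W_\sigma\ge W$, the first assertion
follows.

Suppose that $W=0$, and choose $F\in\calA$ with
$\|\nabla F_p\|_{L^n}\le\delta$ for all $p$. For small $\delta$,
Lemma~\ref{lem:smooth}(c) shows that $F^r$ is defined for all $r\le r_0$, so
$F^{r_0}\in\calA$. Its slices are $C\delta$-Lipschitz by part (b), hence have
oscillation at most $1$. For fixed $x_0\in M$, the homotopy
$\Pi\big((1-t)F^{r_0}_p+tF^{r_0}_p(x_0)\big)$ shows that $\calA$ is trivial.
\end{proof}

\section{From chords in the cone to critical maps}\label{sec:crit}

For $\sigma>0$ write $E_\sigma(u)=\int_Mf_\sigma(|\nabla u|)$, where
\[
 f_\sigma(s)=\frac{s^n}n+\frac{\sigma s^{2n}}{2n},\qquad\text{and put}\qquad
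 e_\sigma(u)=f_\sigma'(|\nabla u|)|\nabla u|=|\nabla u|^n+\sigma|\nabla u|^{2n}.
\]
The function $e_\sigma(u)$ is the derivative of the energy density under
dilations of the cone. In this section we construct critical maps of $E_\sigma$
and derive the two properties of them that are used later.

\subsection{Semiconvexity on sublevels}

For $u,v\in C(M,X)$ with $\|u-v\|\le1$ put $[u,v]_t=\Pi((1-t)u+tv)$. At each
point of $M$ this is the radial projection of the chord to the arc. It depends
continuously on $(u,v,t)$, and \eqref{eq:proj} gives
\begin{equation}\label{eq:move}
 \|[u,v]_t-u\|\le2t .
\end{equation}
The next statement is the counterpart for maps of \cite[Thm.~3.8]{Las}. As
there, the convexity defect is linear in the energy level.

\begin{proposition}[Transfer of convexity]\label{prop:convex}
Let $\|u-v\|\le1$ and $E_\sigma(u),E_\sigma(v)\le L$. With $c_n=4(4/3)^n$,
\[
 E_\sigma([u,v]_t)\le(1-t)E_\sigma(u)+tE_\sigma(v)+c_nL\,t(1-t)\|u-v\|^2
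 \qquad(0\le t\le1).
\]
\end{proposition}

\begin{proof}
Let $c=(1-t)u+tv$ and $a=t(1-t)\|u-v\|^2\le\frac14$. By \eqref{eq:chord} and
the convexity of $f_\sigma$,
\[
 \int f_\sigma(|\nabla c|)\le(1-t)E_\sigma(u)+tE_\sigma(v)\le L .
\]
By \eqref{eq:sector}, $|c|^2\ge1-a$. Since
$f_\sigma(\lambda s)\le\lambda^{2n}f_\sigma(s)$ for $\lambda\ge1$, the
projection multiplies the energy by at most $(1-a)^{-n}\le1+c_na$.
\end{proof}

\subsection{Critical maps at the min--max level}

For a semiconvex function, a critical point is a point that minimises up to a
quadratic error. We take this as the definition.

\begin{definition}[Critical maps]
A map $u\in W^{1,2n}(M,X)$ is \emph{critical for $E_\sigma$} if there is $K$
such that $E_\sigma(v)\ge E_\sigma(u)-K\|u-v\|^2$ for all $v\in C(M,X)$ with
$\|u-v\|<1$.
\end{definition}

In the next proof we compare $E_\sigma(v)+K\|u-v\|^2$ with the min--max level,
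and not with $E_\sigma(u)$. The resulting condition on $u$ is open, so
continuity of the energy is not needed.

\begin{proposition}[Min--max]\label{prop:minmax}
Let $\sigma>0$ be a point at which the derivative $W'_\sigma$ exists. Then
$E_\sigma$ has a critical map $u$ with $E_\sigma(u)=W_\sigma$ and
$G(u)\le W'_\sigma+3$.
\end{proposition}

\begin{proof}
Put $\ell=W_\sigma$, $\Lambda=W'_\sigma+3$ and $K=c_n(\ell+1)$. The set
$\calK=\{E_\sigma\le\ell,\ G\le\Lambda\}$ is compact in $C(M,X)$.

\emph{Step 1 (almost optimal families).} For small $h>0$ choose $F^h\in\calA$
with
\[
 \sup_pE_{\sigma+h}(F^h_p)\le\ell+(\Lambda-1)h\le\ell+1 .
\]
Call a slice \emph{high} if $E_\sigma(F^h_p)\ge\ell-h$. Since
$E_{\sigma+h}=E_\sigma+hG$, high slices lie in the compact set
$\{G\le\Lambda\}$. Their limit points as $h\to0$ lie in $\calK$, by lower
semicontinuity. Hence any given neighbourhood of $\calK$ contains all high
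slices once $h$ is small.

\emph{Step 2 (a deformation).} Suppose that for every $u\in\calK$ there is $v$
with $\|u-v\|<1$ and $E_\sigma(v)+K\|u-v\|^2<\ell$. By compactness there are
open balls $B(u_i,s_i)$, $1\le i\le k$, covering $\calK$, maps $v_i$ and a
number $\gamma>0$ such that
\begin{equation}\label{eq:cover}
 \|u-v_i\|<1,\qquad E_\sigma(v_i)+K\|u-v_i\|^2\le\ell-\gamma
 \qquad\text{for }u\in B(u_i,3s_i).
\end{equation}
Take continuous $\chi_i:C(M,X)\to[0,1]$, equal to $1$ on $B(u_i,s_i)$ and to
$0$ outside $B(u_i,2s_i)$. Fix $t\in(0,1)$ with $2kt<\min_is_i$. Define
\[
 T_0u=u,\qquad T_iu=[T_{i-1}u,v_i]_{t\chi_i(u)},
\]
where $T_iu=T_{i-1}u$ if $\chi_i(u)=0$. If $\chi_i(u)>0$, then
$T_{i-1}u\in B(u_i,3s_i)$ by \eqref{eq:move}. So $T=T_k$ is well defined and
continuous. Decreasing $t$ to $0$ gives a homotopy from $T$ to the identity.

\emph{Step 3 (the energy drops).} Let $E_\sigma(u)\le\ell+1$ and
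$\tau_i=t\chi_i(u)$. By induction, Proposition~\ref{prop:convex} with
$L=\ell+1$ and \eqref{eq:cover} give
$E_\sigma(T_iu)\le(1-\tau_i)E_\sigma(T_{i-1}u)+\tau_i(\ell-\gamma)$. Hence
\[
 E_\sigma(Tu)\le\theta E_\sigma(u)+(1-\theta)(\ell-\gamma),\qquad
 \theta=\prod_i(1-\tau_i).
\]
Apply this to $u=F^h_p$ with $h$ small. For a high slice, Step~1 gives
$\theta\le1-t$, so $E_\sigma(Tu)\le\ell+\Lambda h-t\gamma$. For every other
slice, $E_\sigma(Tu)\le\ell-\min\{h,\gamma\}$. If $\Lambda h<t\gamma$, the
family $TF^h\in\calA$ contradicts the definition of $\ell$.

Thus some $u\in\calK$ satisfies $E_\sigma(v)+K\|u-v\|^2\ge\ell$ whenever
$\|u-v\|<1$. The choice $v=u$ gives $E_\sigma(u)=\ell$, and so $u$ is critical.
\end{proof}

\begin{corollary}[A good sequence]\label{cor:seq}
There are $\sigma_j\downarrow0$ and critical maps $u_j$ of $E_{\sigma_j}$ such
that
\begin{equation}\label{eq:entropy}
 E(u_j)\to W,\qquad Q_j\log\frac1{\sigma_j}\to0,\qquad\text{where }
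 Q_j=\sigma_j\int_M|\nabla u_j|^{2n}.
\end{equation}
\end{corollary}

\begin{proof}
The derivative of the monotone function $W_\sigma$ exists a.e.\ and is
integrable near $0$, whereas $1/(\sigma\log\frac1\sigma)$ is not integrable. So
$\sigma W'_\sigma\log\frac1\sigma\to0$ along some sequence. Apply
Proposition~\ref{prop:minmax} and Lemma~\ref{lem:width}.
\end{proof}

\subsection{Variations of the target and of the domain}

The first variation moves $u$ along chords towards a map $w$. We allow $w$ to
take values in the cone and to be far from $u$, so that smoothed maps can be
used without projecting them.

\begin{lemma}[Variational inequality]\label{lem:EL}
Let $u$ be critical for $E_\sigma$. Let $\eta\ge0$ be Lipschitz, and let $w$ be
a $\BB$-valued map of class $W^{1,2n}$ near the support of $\eta$. Then
\begin{equation}\label{eq:EL}
 \int\eta\,\langle u,w\rangle\,e_\sigma(u)\le
 \int f_\sigma'(|\nabla u|)\big(\eta|\nabla w|+|u-w||\nabla\eta|\big).
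\end{equation}
\end{lemma}

\begin{proof}
We may assume $\eta\le1$. For small $t>0$ put $c_t=(1-t\eta)u+t\eta w$ and
$v_t=\Pi c_t$. Then $\|v_t-u\|\le4t$. By \eqref{eq:sector},
$|c_t|\ge\langle u,c_t\rangle=1-t\eta(1-\langle u,w\rangle)$. So
Lemma~\ref{lem:chord} gives
\[
 |\nabla v_t|\le a_t:=
 \frac{(1-t\eta)|\nabla u|+t\eta|\nabla w|+t|u-w||\nabla\eta|}
 {1-t\eta(1-\langle u,w\rangle)} .
\]
We have $a_0=|\nabla u|$, and criticality gives
$\int f_\sigma(a_t)\ge\int f_\sigma(a_0)-16Kt^2$. Differentiating at $t=0$,
which dominated convergence permits, we obtain \eqref{eq:EL}.
\end{proof}

Maps of class $W^{1,2n}$ are slightly better than $\frac12$-H\"older. This is
just enough for the quadratic error to be negligible under deformations of $M$.

\begin{lemma}[Stationarity]\label{lem:stat}
Let $u$ be critical for $E_\sigma$ and put $Q=\sigma\int_M|\nabla u|^{2n}$. For
every smooth vector field $Z$ on $M$,
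\begin{equation}\label{eq:stat}
 \Big|\int_M\Big(|\nabla u|^{n-2}\langle\pi_u,\nabla Z\rangle
 -\frac1n|\nabla u|^n\dv Z\Big)\Big|\le CQ\,\|\nabla Z\|_{L^\infty}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi_s$ be the flow of $Z$. By Morrey's embedding, with $C'$ depending on
$Z$,
\[
 \|u\circ\Phi_s-u\|^2\le C'|s|\sup_x\|\nabla u\|^2_{L^{2n}(B_{C'|s|}(x))}
 =o(|s|).
\]
Hence $E_\sigma(u\circ\Phi_s)\ge E_\sigma(u)-o(|s|)$. By \ref{S1} the left-hand
side is the energy of $u$ for the pushed-forward metric of $M$, so it is
differentiable in $s$. Its derivative at $0$ must vanish:
\[
 \int_M\Big(\big(|\nabla u|^{n-2}+\sigma|\nabla u|^{2n-2}\big)
 \langle\pi_u,\nabla Z\rangle-f_\sigma(|\nabla u|)\dv Z\Big)=0 .
\]
The terms containing $\sigma$ are bounded by the right-hand side of
\eqref{eq:stat}.
\end{proof}

\section{Uniform estimates and limits}\label{sec:reg}

This section uses only \eqref{eq:EL}, with three choices of $w$. Constants give
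a H\"older estimate, smoothed limits give strong convergence, and midpoints
give local minimality.

\subsection{Small energy}

\begin{proposition}[H\"older estimate]\label{prop:eps}
There are $\eps_0>0$ and $\beta\in(0,1)$, depending only on $M$, with the
following property. If $u$ is critical for $E_\sigma$, $r\le r_0$ and
$\eps:=\int_{B_{2r}(x)}e_\sigma(u)\le\eps_0$, then
\[
 |u(y)-u(z)|\le C\eps^{1/n}\big(d(y,z)/r\big)^\beta\qquad(y,z\in B_r(x)).
\]
\end{proposition}

\begin{proof}
\emph{Step 1 (balls of small oscillation).} Let $B_s(y)\subset B_{2r}(x)$ with
$\osc_{B_s(y)}u\le1$, and put $A=B_s(y)\setminus B_{s/2}(y)$. In \eqref{eq:EL}
take the constant $w=u(z)$, $z\in A$, and a cutoff $\eta$ that equals $1$ on
$B_{s/2}(y)$, vanishes outside $B_s(y)$ and has $|\nabla\eta|\le2/s$. On
$B_s(y)$ we have $\langle u,w\rangle=1-\frac12|u-w|^2\ge\frac12$. Therefore
\[
 \frac12\int_{B_{s/2}(y)}e_\sigma(u)\le
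 \int_A\big(|\nabla u|^{n-1}+\sigma|\nabla u|^{2n-1}\big)\frac{2|u-u(z)|}s .
\]
Use $a^{q-1}b\le a^q+b^q$ for $q=n$ and $q=2n$, average over $z$, and apply
\ref{S2}. This gives $\int_{B_{s/2}(y)}e_\sigma(u)\le C\int_Ae_\sigma(u)$, that
is,
\[
 \int_{B_{s/2}(y)}e_\sigma(u)\le\frac C{C+1}\int_{B_s(y)}e_\sigma(u).
\]
The same holds for all balls inside $B_s(y)$. Iteration and the Dirichlet
growth theorem give $\beta\in(0,1)$ with
\begin{equation}\label{eq:holder}
 |u(z)-u(z')|\le C\eps^{1/n}\big(d(z,z')/s\big)^\beta
 \qquad(z,z'\in B_{s/4}(y)).
\end{equation}

\emph{Step 2 (the oscillation is small).} Put $\rho(y)=2r-d(x,y)$. Let $\tau$
be the largest number in $(0,\frac12]$ such that $u$ has oscillation at most
$1$ on the open ball $B_{\tau\rho(y)}(y)$ for all $y\in B_{2r}(x)$. It exists
because $u$ is uniformly continuous.

Suppose that $\tau<\frac12$, and put $\tau'=\min\{2\tau,\frac12\}$. For
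$y'\in B_{\tau'\rho(y)}(y)$ we have $\rho(y')\ge\rho(y)/2$. By
\eqref{eq:holder}, the oscillation on $B_{\tau\rho(y)/8}(y')$ is then at most
$C\eps^{1/n}$. Each radius of $B_{\tau'\rho(y)}(y)$ is covered by a chain of
$17$ such balls. So the oscillation on $B_{\tau'\rho(y)}(y)$ is at most
$34C\eps_0^{1/n}\le1$ if $\eps_0$ is small, which contradicts the choice of
$\tau$.

Thus $\tau=\frac12$, and \eqref{eq:holder} holds with $s=r/2$ for all
$y\in B_r(x)$. Chaining these estimates finishes the proof.
\end{proof}

\subsection{Limits at all scales}

We call $u\in W^{1,n}_{\rm loc}(U,X)$ a \emph{weak solution} on $U$ if
\begin{equation}\label{eq:EL0}
 \int\eta\,\langle u,w\rangle|\nabla u|^n\le
 \int|\nabla u|^{n-1}\big(\eta|\nabla w|+|u-w||\nabla\eta|\big)
\end{equation}
for all locally Lipschitz $w:U\to\BB$ and all Lipschitz $\eta\ge0$ with compact
support in $U$. This condition is conformally invariant.

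From now on $(u_j,\sigma_j)$ is the sequence of Corollary~\ref{cor:seq}, and
$\mu_j$ is the measure with density $e_{\sigma_j}(u_j)$. Thus $\mu_j(M)\to nW$.
A \emph{frame} is one of the following:
\begin{itemize}
\item the manifold $N=M$, with scales $s_j=1$;
\item the space $N=\R^n$, with charts $z\mapsto\exp_{y_j}(s_jz)$ such that
 $s_j\to0$ and $\sigma_js_j^{-n}\to0$.
\end{itemize}
In a frame we divide distances by $s_j$ and regard $u_j$ and $\mu_j$ as defined
on an exhaustion of $N$. On $\R^n$ the rescaled metrics converge to the
Euclidean one. Inequality \eqref{eq:EL} holds in the frame with
$\sigma_js_j^{-n}$ in place of $\sigma_j$. The measures $\mu_j$, the numbers
$Q_j$ and Proposition~\ref{prop:eps} are unaffected by the rescaling.

\begin{proposition}[Compactness]\label{prop:compact}
In every frame there are a subsequence, a finite set $S\subset N$ and a weak
solution $u$ on $N\setminus S$ of finite energy such that $u_j\to u$ locally
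uniformly on $N\setminus S$ and
\[
 \mu_j\rightharpoonup\nu=|\nabla u|^n\dd\mathrm{vol}+\sum_{z\in S}m_z\delta_z,
 \qquad m_z\ge\eps_0 .
\]
\end{proposition}

\begin{proof}
Pass to a subsequence with $\mu_j\rightharpoonup\nu$, and let $S$ be the set of
atoms of mass at least $\eps_0$. By Proposition~\ref{prop:eps} and the
Arzel\`a--Ascoli theorem, a further subsequence converges locally uniformly
off $S$ to a map $u$. It has finite energy by \ref{S4}.

Let $\eta$ and $w$ be as in \eqref{eq:EL0} with $U=N\setminus S$. On the
support of $\eta$,
\[
 \sigma_js_j^{-n}\int|\nabla u_j|^{2n-1}\le
 \sigma_js_j^{-n}\int\big(1+|\nabla u_j|^{2n}\big)\to0 .
\]
Hence \eqref{eq:EL} gives
\begin{equation}\label{eq:limEL}
 \int\eta\langle u,w\rangle\dd\nu\le\liminf_j\int|\nabla u_j|^{n-1}
 \big(\eta|\nabla w|+|u-w||\nabla\eta|\big).
\end{equation}
Take $w=S_ru$, use $a^{n-1}b\le\frac{n-1}na^n+\frac1nb^n$ in the first term on
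the right, and let $r\to0$. By Lemma~\ref{lem:smooth},
\[
 \int\eta\dd\nu\le\frac{n-1}n\int\eta\dd\nu+\frac1n\int\eta|\nabla u|^n .
\]
So $\nu\le|\nabla u|^n\dd\mathrm{vol}$ off $S$. On the other hand, every weak
$L^n$ limit $h$ of $|\nabla u_j|$ satisfies $|\nabla u|\le h$ and
$h^n\dd\mathrm{vol}\le\nu$. All three inequalities are therefore equalities
off $S$. By uniform convexity, $|\nabla u_j|\to|\nabla u|$ in
$L^n_{\rm loc}(N\setminus S)$, and \eqref{eq:limEL} becomes \eqref{eq:EL0}.
\end{proof}

\subsection{Continuous weak solutions minimise locally}

When $u$ is compared with the midpoint between $u$ and a competitor, the radial
term causes a loss and \eqref{eq:mid} provides a gain. Where $u$ has small
oscillation, a Hardy inequality shows that the gain is larger.

\begin{lemma}[Local minimality]\label{lem:min}
Let $N$ be a closed Riemannian $n$-manifold and $S\subset N$ a finite set. If
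$u:N\to X$ is continuous and is a weak solution of finite energy on
$N\setminus S$, then $u$ is $n$-harmonic on $N$.
\end{lemma}

\begin{proof}
\emph{Step 1 (more test maps).} Points have zero $n$-capacity. Hence
$u\in W^{1,n}(N,X)$. For the same reason every bounded $\eta\ge0$ in
$W^{1,n}(N)$ is the limit, a.e.\ and in $W^{1,n}$, of uniformly bounded
nonnegative Lipschitz functions supported in $N\setminus S$. So \eqref{eq:EL0}
holds for such $\eta$ and Lipschitz $w$. Replacing $w$ by $S_rw$ and letting
$r\to0$, we extend it to all $w\in W^{1,n}(N,\BB)$.

\emph{Step 2 (Hardy inequality).} Let $B$ be a ball on which
$|u-p|\le\frac14$ for some $p\in X$. Let $v\in W^{1,n}(N,X)$ agree with $u$
outside $B$, and put $\varphi=|u-v|$. With $w=p$ and $\eta=\varphi^2$,
\eqref{eq:EL0} gives
$\frac{31}{32}\int\varphi^2|\nabla u|^n\le
\frac12\int|\nabla u|^{n-1}\varphi|\nabla\varphi|$.
By the Cauchy--Schwarz inequality,
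\begin{equation}\label{eq:hardy}
 \int_B\varphi^2|\nabla u|^n\le\frac12\int_B|\nabla u|^{n-2}|\nabla\varphi|^2 .
\end{equation}

\emph{Step 3 (comparison).} Now take $\eta=1$ and $w=\frac12u+\frac12v$. The
contributions of $N\setminus B$ cancel, and
$\langle u,w\rangle=1-\varphi^2/4$ by \eqref{eq:sector}. Using
$|\nabla u||\nabla w|\le\frac12|\nabla u|^2+\frac12|\nabla w|^2$ and
\eqref{eq:mid}, we get
\[
 \int_B\Big(1-\frac{\varphi^2}4\Big)|\nabla u|^n\le
 \int_B|\nabla u|^{n-2}\Big(\frac34|\nabla u|^2+\frac14|\nabla v|^2
 -\frac18|\nabla\varphi|^2\Big).
\]
With \eqref{eq:hardy} this yields
$\int_B|\nabla u|^n\le\int_B|\nabla u|^{n-2}|\nabla v|^2$. H\"older's inequality
now gives $\int_B|\nabla u|^n\le\int_B|\nabla v|^n$.
\end{proof}

\section{Necks, bubbles and the main theorem}\label{sec:main}

Two things remain: the limits must be continued across $S$, and the masses
$m_z$ must be identified. Both follow from one estimate on long annuli.

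\subsection{The neck estimate}

On an annulus of small energy, the variational inequality says that almost all
of the energy is radial. Stationarity says that the radial share is $1/n$. The
two statements are compatible only if the energy is controlled by the ends of
the annulus. For a fixed centre $y\in M$ write
$A(a,b)=B_b(y)\setminus B_a(y)$.

\begin{lemma}[Necks]\label{lem:neck}
There is $\eps_1\in(0,\eps_0]$, depending only on $M$, with the following
property. Let $u$ be critical for $E_\sigma$, let $\mu$ be the measure with
density $e_\sigma(u)$, and put $Q=\sigma\int_M|\nabla u|^{2n}$. If
$0<4a\le b\le r_0$ and $\mu(A(a/2,2b))\le\eps_1$, then
\[
 \mu(A(a,b))\le C\Big[\mu(A(a,2a))+\mu(A(b/2,b))+b^2\mu(M)+Q\log\frac ba\Big].
\]
\end{lemma}

\begin{proof}
Denote the bracket by $\mathcal R$, put $A=A(a,b)$, and use polar coordinates
$(r,\theta)$ around $y$.

\emph{Step 1 (the radial share).} Let $Z=\psi(r)\,r\partial_r$, where
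$\psi=\log(b/a)$ on $[0,a]$, $\psi=\log(b/r)$ on $[a,b]$, and $\psi=0$ for
$r\ge b$. By smoothing $\psi$ we see that \eqref{eq:stat} holds for $Z$. We
have
\[
 \nabla Z=\psi\,\big(\mathrm{Id}+O(r^2)\big)-\mathbf 1_A\,\partial_r\otimes
 \mathrm dr,\qquad r^2\psi\le b^2,\qquad|\nabla Z|\le C\log\frac ba .
\]
The term $\psi\,\mathrm{Id}$ contributes nothing to the left-hand side of
\eqref{eq:stat}. Therefore
\begin{equation}\label{eq:poho}
 \int_A|\partial_ru|^n\le\int_A|\nabla u|^{n-2}|\partial_ru|^2
 \le\frac1n\int_A|\nabla u|^n+C\mathcal R .
\end{equation}

\emph{Step 2 (comparison with radial maps).} For $\omega\in S^{n-1}$ put
$w_\omega(r,\theta)=u(r,\omega)$. For a.e.\ $\omega$ this map is of class
$W^{1,2n}$ near $\bar A$, and
$|\nabla w_\omega|(r,\theta)=|\partial_ru|(r,\omega)$. Cover the sphere of
radius $r\in[a,b]$ by boundedly many balls of radius $r/4$ centred on it.
Proposition~\ref{prop:eps} shows that $u$ has oscillation at most
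$C\eps_1^{1/n}$ on this sphere. For small $\eps_1$ we thus have
$\langle u,w_\omega\rangle\ge1-\frac1{4n}$ on $A$.

Let $\eta$ be a radial cutoff that equals $1$ on $A(2a,b/2)$, vanishes outside
$A$ and satisfies $0\le\eta\le1$ and $|\nabla\eta|\le C/r$. Put
$A'=A\setminus A(2a,b/2)$. By \eqref{eq:EL} and Young's inequality,
\begin{align*}
 \Big(1-\frac1{4n}\Big)\int\eta|\nabla u|^n\le{}&
 \frac{n-1}n\int\eta|\nabla u|^n+\frac1n\int_A|\nabla w_\omega|^n
 +\sigma\int_A\big(|\nabla u|^{2n}+|\nabla w_\omega|^{2n}\big)\\
 &+C\int_{A'}\Big(e_\sigma(u)+\frac{|u-w_\omega|^n}{r^n}
 +\sigma\frac{|u-w_\omega|^{2n}}{r^{2n}}\Big).
\end{align*}
Average over $\omega$. The volume density is $r^{n-1}(1+O(r^2))$, and \ref{S2}
on spheres bounds the average of the last term by $C\mu(A')$. We obtain
\[
 \frac3{4n}\int_A|\nabla u|^n\le\frac1n\int_A|\partial_ru|^n+C\mathcal R .
\]
Since $\frac1n\le\frac12<\frac34$, \eqref{eq:poho} now gives
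$\int_A|\nabla u|^n\le C\mathcal R$. Finally
$\mu(A)\le\int_A|\nabla u|^n+Q$.
\end{proof}

\subsection{Points of concentration}

\begin{proposition}[Atoms consist of spheres]\label{prop:atoms}
Let $u$ and $\nu$ be the limits in some frame, and let $z$ be an atom of $\nu$
of mass $m$. Then $u$ has a H\"older continuous extension to a neighbourhood of
$z$, and $m/n$ is the total energy of finitely many H\"older continuous
$n$-harmonic maps $S^n\to X$.
\end{proposition}

\begin{proof}
Put $\eps=\eps_1/2$, so that $m\ge2\eps$. We argue by induction on
$\lceil m/\eps\rceil$, simultaneously for all frames and subsequences. We may
thus assume the statement for atoms of mass at most $m-\eps$. Constants in this
proof may also depend on $W$.

\emph{Step 1 (the next frame).} Fix a small closed ball $B$ around $z$ that
contains no other atom and has $\nu(B)<m+\eps$. Among the balls of the $j$-th
rescaled metric that are centred in $B$ and have $\mu_j$-measure $m-\eps$, let
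$B_{t_j}(z_j)$ have the smallest radius. Such a ball exists for large $j$,
since $\mu_j$ is absolutely continuous. Moreover $t_j\to0$ and $z_j\to z$.

In $M$ this ball has radius $r_j=s_jt_j$. The Cauchy--Schwarz inequality gives
\[
 \eps\le m-\eps\le Q_j+C\big(Q_j\,r_j^n/\sigma_j\big)^{1/2},
\]
so $\sigma_jr_j^{-n}\to0$. The centres $z_j$ and the scales $r_j$ therefore
define a frame. Let $\phi$ and $\nu'$ be the limits given by
Proposition~\ref{prop:compact} in that frame. Every atom of $\nu'$ has mass at
most $m-\eps$. Otherwise a ball of radius $t_j/2$ centred in $B$ would have
$\mu_j$-measure larger than $m-\eps$ for large $j$.

\emph{Step 2 (the annulus between the frames).} Let $\rho$ be small, and let
$R\ge2$ be so large that $B_R\subset\R^n$ contains all atoms of $\nu'$. For
large $j$,
\[
 \mu_j\big(B_{2\rho}(z_j)\setminus B_{t_j}(z_j)\big)\le(m+\eps)-(m-\eps)=\eps_1 .
\]
So Lemma~\ref{lem:neck} applies with $a=Rr_j$ and $b=\rho s_j$. Eventually
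$r_j^n\ge\sigma_j$, hence $Q_j\log(b/a)\to0$ by \eqref{eq:entropy}. In the
limit,
\begin{equation}\label{eq:three}
 0\le\nu(B_\rho(z))-\nu'(B_R)\le
 C\big[\nu'(B_{2R}\setminus B_R)+\nu(B_\rho(z)\setminus B_{\rho/2}(z))+\rho^2\big].
\end{equation}
Letting $\rho\to0$ and $R\to\infty$ gives $\nu'(\R^n)=m$.

\emph{Step 3 (decay at both ends).} Put $h(\rho)=\nu(B_\rho(z))-m$ and
$k(R)=\nu'(\R^n\setminus B_R)$. These are the integrals of $|\nabla u|^n$ over
$B_\rho(z)$ and of $|\nabla\phi|^n$ over $\R^n\setminus B_R$. The middle term of
\eqref{eq:three} equals $h(\rho)+k(R)$. Taking one of the two limits at a time,
we find
\[
 h(\rho)\le C\big[h(\rho)-h(\rho/2)+\rho^2\big],\qquad
 k(R)\le C\big[k(R)-k(2R)\big].
\]
By iteration, $h(\rho)=O(\rho^\alpha)$ and $k(R)=O(R^{-\alpha})$ for some
$\alpha>0$.

The estimate of Proposition~\ref{prop:eps} passes to the limit. On
$B_\rho(z)\setminus B_{\rho/2}(z)$ it gives
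$|u(x)-u(x')|=O\big(\rho^{\alpha/n}(d(x,x')/\rho)^\beta\big)$. Summing over
dyadic annuli, we see that $u$ extends H\"older continuously to $z$. In the same
way $\phi$ extends H\"older continuously to the point $\infty$ of
$S^n=\R^n\cup\{\infty\}$.

\emph{Step 4 (conclusion).} By Step~1 the induction hypothesis applies to all
atoms of $\nu'$. In particular $\phi$ is H\"older continuous on $S^n$. By
conformal invariance it is a weak solution outside a finite subset of $S^n$, so
it is $n$-harmonic by Lemma~\ref{lem:min}. Finally $m=\nu'(\R^n)$ is the sum of
$nE(\phi)$ and the masses of the atoms of $\nu'$, and these masses have the
required form.
\end{proof}

\subsection{The min--max theorem and harmonic spheres}

\begin{theorem}[The width is attained]\label{thm:main}
Let $X$ be a compact geodesic locally $\CAT(1)$ space, $M$ a closed connected
Riemannian manifold of dimension $n\ge2$, and $P$ a nonempty compact metric
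space. Let $\calA$ be a homotopy class of continuous maps $P\to C(M,X)$, with
width $W$. Then there are an $n$-harmonic map $u:M\to X$ and nonconstant
$n$-harmonic maps $\phi_1,\dots,\phi_l:S^n\to X$, $l\ge0$, all H\"older
continuous, such that
\[
 W=E(u)+\sum_{i=1}^lE(\phi_i).
\]
If $\calA$ is not trivial, then $W>0$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:compact} in the frame $M$. Since $M$ is compact,
\[
 nW=\nu(M)=nE(u)+\sum_{z\in S}m_z .
\]
By Proposition~\ref{prop:atoms}, $u$ is H\"older continuous on $M$, and each
$m_z/n$ is the energy of finitely many $n$-harmonic spheres. We discard the
constant ones. Lemma~\ref{lem:min} shows that $u$ is $n$-harmonic, and the last
assertion is part of Lemma~\ref{lem:width}.
\end{proof}

\begin{corollary}[Existence of spheres]\label{cor:spheres}
Let $X$ be a compact geodesic locally $\CAT(1)$ space and $n\ge2$. If
$\pi_k(X)\ne0$ for some $k\ge n$, then there is a nonconstant $n$-harmonic map
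$S^n\to X$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} with $M=S^n$, it suffices to find a nontrivial class.
For $k=n$ let $P$ be a point. For $k>n$ let $P=S^{k-n}$, and let
$F:P\to\Omega^nX\subset C(S^n,X)$ represent a nonzero element of
$\pi_{k-n}(\Omega^nX)=\pi_k(X)$.

Evaluation at the base point is a fibration $C(S^n,X)\to X$ with fibre
$\Omega^nX$, and the constant maps form a section. Hence the inclusion of the
fibre is injective on $\pi_{k-n}$, and $F$ is not null-homotopic in $C(S^n,X)$.
Suppose that $F$ were homotopic to a family of constants $c:P\to X$. Evaluating
this homotopy at the base point would show that $c$ is null-homotopic. Then $F$
would be null-homotopic too.
\end{proof}

In dimension two, known results on local minimisers give more information.
Here the metric of $X$ is not rescaled.

\begin{corollary}[The Sacks--Uhlenbeck theorem]\label{cor:two}
Let $X$ be a compact geodesic locally $\CAT(1)$ space. If $X$ is not aspherical,
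there is a nonconstant, Lipschitz, weakly conformal harmonic map $S^2\to X$.
The width of every nontrivial class of families of maps $S^2\to X$ is the total
area of finitely many such spheres, and it is at least $4\pi$.
\end{corollary}

\begin{proof}
Let $\phi:S^2\to X$ be nonconstant and harmonic. An energy minimising map from
a smooth domain into a sufficiently small ball of a $\CAT(1)$ space is locally
Lipschitz \cite[Thm.~1.2]{B1}. So $\phi$ is Lipschitz. A local minimiser is
stationary, so the Hopf differential of $\pi_\phi$ is holomorphic. On $S^2$ it
therefore vanishes. Thus $\pi_\phi=\lambda g_{S^2}$, and $E(\phi)=\int\lambda$
is the area of $\phi$.

By Mese's theorem \cite{Mese}, the conformal factor $\tilde\lambda$ of a
nonconstant weakly conformal local minimiser into a space of curvature at most
$1$ satisfies $\Delta\log\tilde\lambda\ge-2\tilde\lambda$ in the sense of
distributions in planar coordinates. On the unit sphere this reads
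$\Delta\log\lambda\ge2-2\lambda$. Testing with the constant $1$ gives
$\int\lambda\ge4\pi$. Now apply Theorem~\ref{thm:main} and
Corollary~\ref{cor:spheres}.
\end{proof}

The constant $4\pi$ is attained by the class of the identity map of the round
$2$-sphere.

\section{Open problems}\label{sec:open}

We end with four questions that our argument does not answer.

\begin{enumerate}[leftmargin=2em]
\item \emph{Length of the necks.} Lemma~\ref{lem:neck} shows that the necks
carry no energy in the limit. It does not show that their images shrink to
points. Can the maps in Theorem~\ref{thm:main} be chosen so that their images
have a connected union?

\item \emph{Morse index.} For smooth targets one expects the index of a
min--max solution to be at most the number of parameters. Our deformation uses
only first-order information, and a second variation would first have to be
defined.

\item \emph{Other targets.} Does Corollary~\ref{cor:spheres} hold for $n=2$ in
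the spaces of \cite{MVW}, which satisfy a local quadratic isoperimetric
inequality? The cone over such a space need not be $\CAT(0)$, so there is no
convexity to transfer.

\item \emph{Minimal surfaces of higher genus.} The conformal class of $M$ is
fixed in Theorem~\ref{thm:main}, and for positive genus the map $u$ need not be
conformal. If the conformal class varies, the compactness used in
Proposition~\ref{prop:minmax} is lost.
\end{enumerate}

\end{document}
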